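\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\cc}{\operatorname{cc}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Conf}{\mathcal{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\levi}{\mathfrak{l}}
\newcommand{\nil}{\mathfrak{u}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

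\begin{document}

\title[Kronecker coefficients for one two-row shape]
{Rigged configurations and Kronecker coefficients for one two-row shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a positive combinatorial rule for the Kronecker coefficient
$g(\lambda,\mu,\gamma)$, where $\gamma$ has at most two rows and $\lambda,\mu$
are arbitrary. The rule counts configurations of type $A$ decorated by trees.
It is linear in the columns of the configuration. Consequently these
coefficients count lattice points in a union of polytopes, and they are in
$\#\mathsf{P}$ even for binary input. Configurations of types $D_{k+1}^{(2)}$
and $D_k^{(1)}$ give rules of the same kind for the two-row constituents of
symmetric and exterior Kronecker squares, and for the plethysms
$s_\gamma[e_2]$ and $s_\gamma[h_2]$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

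Rigged configurations came out of the work of Kerov, Kirillov and
Reshetikhin~\cite{KKR} on the Bethe Ansatz. They count highest weight vectors in
tensor products of Kirillov--Reshetikhin (KR) modules~\cite{HKOTY,KSS}, and they
often display symmetries which are hard to see on tableaux. Okado, Sakamoto and
Schilling~\cite{OSS} exploited this for the KR crystals of type $D_n^{(1)}$.
They described the elements which are highest for a Levi subalgebra by rigged
configurations, and let the hidden symmetry act there. Their key observation is
that the description is linear: a configuration is the sum of contributions
from single columns.

Here we use rigged configurations for the Kronecker problem. Let $[\lambda]$ be the
irreducible representation of the symmetric group indexed by $\lambda$, and let
$g(\lambda,\mu,\gamma)$ be the multiplicity of $[\gamma]$ in
$[\lambda]\otimes[\mu]$. The study of these numbers goes back to
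Murnaghan~\cite{Mur}, and finding a positive rule for them is Problem~10 in
Stanley's list~\cite{Sta}. With two of the partitions unrestricted, the main
known case is Blasiak's rule for a hook $\gamma$~\cite{Bl}. For a two-row shape
$\gamma$, rules are known under further conditions:
\begin{itemize}
\item $\mu$ also has two rows~\cite{RW,Ros,BMS};
\item the first row or column of $\lambda$ has length at least
$2\gamma_2-1$~\cite{BO};
\item $\lambda=\mu$ is a rectangle~\cite{PPS}.
\end{itemize}
Our first main result (Theorem~\ref{theorem.main}) removes all conditions on
$\lambda$ and $\mu$.

The coefficients in question count highest weight vectors in
$S(\nil\otimes\C^2)$, where $\nil$ is a space of matrices on which a Levi
subalgebra acts. The vectors which are highest for the Levi subalgebra are
counted by rigged configurations for three very wide KR modules. The remaining
symmetry is the action of $\sltwo$ on $\C^2$, and each configuration $\nu$
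contributes a whole $\sltwo$-module:
\begin{equation}\label{equation.intro}
 \bigoplus_{\ell(\gamma)\le2}V_{\gamma_1-\gamma_2}^{\oplus g(\lambda,\mu,\gamma)}
 \;\cong\;\bigoplus_\nu\ \bigotimes_{a,i}S^{m_i^{(a)}}V_{p_i^{(a)}} .
\end{equation}
Here $V_p=S^p\C^2$, and $m_i^{(a)}$ and $p_i^{(a)}$ are the row multiplicities and
vacancy numbers of $\nu$. Each factor on the right is a multiplicity space of
the same kind for $\sltwo$. Hence the decomposition can be repeated until only
the Clebsch--Gordan rule is needed.

Linearity gives our second main result (Theorem~\ref{theorem.polytope}). For
partitions with a bounded number of rows only finitely many columns can occur in
$\nu$, and all conditions in the rule are linear in their multiplicities. So
$g(\lambda,\mu,\gamma)$ counts lattice points in finitely many polytopes, and it
is in $\#\mathsf P$ when the parts are written in binary. For general Kronecker
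coefficients membership in $\mathsf{GapP}$ is known~\cite{BI}.

The method is not tied to type $A$. Type $D_{k+1}^{(2)}$ separates the two-row
constituents of $S^2[\lambda]$ from those of $\Lambda^2[\lambda]$ for every
$\lambda$ (Theorem~\ref{theorem.square}); see~\cite{BB} for this splitting
problem. The spin node of type $D_k^{(1)}$ gives the Schur expansions of
$s_\gamma[e_2]$ and $s_\gamma[h_2]$ for two-row $\gamma$
(Theorem~\ref{theorem.main}), a case of Problem~9 in~\cite{Sta}. We also obtain
all reduced Kronecker coefficients with one two-row index
(Corollary~\ref{corollary.reduced}).

Two ingredients are taken from earlier work. In type $A$, the character identity
behind~\eqref{equation.intro} is Kirillov's formula for the principal
specialization of $s_\lambda*s_\mu$, which he used to prove
unimodality~\cite{K92,K15}. Its rank one case is the KOH identity of O'Hara and
Zeilberger~\cite{OH,Z}. The idea of iterating that identity along a tree and
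marking the leaves is due to Pak, Panova and Swanson~\cite{PPS}, who treated
rectangular Kronecker coefficients and the two-row constituents of plethysms.
What is added here, as far as we know, is the resulting rule for arbitrary
$\lambda$ and $\mu$, its linear form, and the results in the two types $D$.

Section~\ref{section.background} collects the facts on multiplicities that we
need. Section~\ref{section.rc} recalls rigged configurations and cuts them into
columns. In Section~\ref{section.sl2} we find the $\sltwo$-structure. The
combinatorial rules and some open questions are in Section~\ref{section.rule}.

\section{Background on multiplicities}\label{section.background}

\subsection{Review of $\sltwo$-modules and notation}

For a partition $\rho$ let $\ell(\rho)$ be the number of parts, $m_i(\rho)$ the
number of parts equal to $i$, and $Q_i(\rho)=\sum_j\min(i,\rho_j)$. We write
$S_\rho$ for the Schur functor. A finite-dimensional $\sltwo$-module $X$ is
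determined by its character $\chi_X(q)$, normalized so that
$\chi_{V_p}(q)=q^{p/2}+q^{p/2-1}+\dots+q^{-p/2}$. Then
\begin{equation}\label{equation.gauss}
 \chi_{S^mV_p}(q)=q^{-mp/2}\qbin{p+m}{m}_q .
\end{equation}

A \textbf{marking} of a sequence $(w_1,\dots,w_L)$ of nonnegative integers is a
sequence of integers $x=(x_1,\dots,x_L)$ such that
\begin{equation}\label{equation.marking}
 0\le x_h\le w_h\quad\text{and}\quad x_h\le\sum_{f<h}(w_f-2x_f)
 \qquad(1\le h\le L).
\end{equation}
Its \textbf{value} is $\val(x)=\sum_h(w_h-2x_h)$. Applying the Clebsch--Gordan
rule from left to right gives
\begin{equation}\label{equation.CG}
 V_{w_1}\otimes\dots\otimes V_{w_L}\cong\bigoplus_xV_{\val(x)} .
\end{equation}

\subsection{Kronecker and plethysm coefficients}

For vector spaces $A,B,W$, Schur--Weyl duality yields
\begin{align}
 S^n(A\otimes B\otimes W)&\cong\bigoplus_{\lambda,\mu\vdash n}
 S_\lambda A\otimes S_\mu B\otimes
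 \bigl([\lambda]\otimes[\mu]\otimes W^{\otimes n}\bigr)^{\mathfrak S_n},
 \label{equation.kronecker}\\
 S^n(\Lambda^2A\otimes W)&\cong\bigoplus_{\gamma\vdash n}
 S_\gamma(\Lambda^2A)\otimes S_\gamma W .\label{equation.plethysm}
\end{align}
The last factor in~\eqref{equation.kronecker} is
$\bigoplus_\gamma(S_\gamma W)^{\oplus g(\lambda,\mu,\gamma)}$. The multiplicity
of $S_\lambda A$ in $S_\gamma(\Lambda^2A)$ is the plethysm coefficient
$\langle s_\gamma[e_2],s_\lambda\rangle$, provided that $\dim A\ge\ell(\lambda)$.
For $W=V_1$ we have $S_\gamma W=V_{\gamma_1-\gamma_2}$ if $\ell(\gamma)\le2$, and
$S_\gamma W=0$ otherwise.

Let $g^+(\lambda,\gamma)$ and $g^-(\lambda,\gamma)$ be the multiplicities of
$[\gamma]$ in $S^2[\lambda]$ and $\Lambda^2[\lambda]$.

\begin{lemma}\label{lemma.trace}
For finite sets of variables $y$ and $w$,
\[
 \sum_{\lambda,\gamma}\bigl(g^+(\lambda,\gamma)-g^-(\lambda,\gamma)\bigr)
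 s_\lambda(y)s_\gamma(w)
 =\prod_h\Bigl(\prod_i\frac1{1-w_hy_i}\prod_{i<j}\frac1{1-w_h^2y_iy_j}\Bigr).
\]
\end{lemma}

\begin{proof}
Take $B=A$ in~\eqref{equation.kronecker}, and regard $y$ and $w$ as diagonal
matrices on $A$ and $W$. Let $\tau$ exchange the two copies of $A$. On
$A\otimes A$ the operator $\tau\circ(y\otimes1)$ has the eigenvalues $y_i$ and
$\pm\sqrt{y_iy_j}$ for $i<j$. So the right side is the trace of
$(\tau\circ(y\otimes1))\otimes w$ on $S(A\otimes A\otimes W)$.

This operator sends the summand $(\lambda,\mu)$ to the summand $(\mu,\lambda)$.
For $\lambda=\mu$ its trace on $S_\lambda A\otimes S_\lambda A$ is
$s_\lambda(y)$. On the last factor it acts by $w$ and exchanges the two copies
of $[\lambda]$, which gives the trace $\sum_\gamma(g^+-g^-)s_\gamma(w)$.
\end{proof}

\subsection{Levi subalgebras}\label{section.levi}

Let $\g$ be a finite-dimensional simple Lie algebra with simple roots $\alpha_a$
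for $a\in I$. We distinguish one node and label it $0$; it is not an affine
node. Write $\varpi$ for its fundamental weight. The \textbf{depth} of
$\xi=\sum_an_a\alpha_a$ is $n_0$. Let $\levi$ be the Levi subalgebra obtained by
deleting the node $0$, let $\Delta$ be the set of roots of positive depth, and
put $\nil=\bigoplus_{\beta\in\Delta}\g_{-\beta}$. Irreducible highest weight
modules over $\g$ and $\levi$ are denoted by $V(\Lambda)$ and $V_\levi(\Lambda)$.

\begin{lemma}\label{lemma.verma}
Let $\Lambda$ be dominant. If the depth of $\xi$ is at most
$\langle\Lambda,\alpha_0^\vee\rangle$, then $e^{\Lambda-\xi}$ has the same
coefficient in $\ch V(\Lambda)$ and in $\ch V_\levi(\Lambda)\ch S(\nil)$.
\end{lemma}

\begin{proof}
The second expression is the character of the parabolic Verma module. The kernel
of its projection onto $V(\Lambda)$ is generated by a singular vector of weight
$\Lambda-(\langle\Lambda,\alpha_0^\vee\rangle+1)\alpha_0$.
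\end{proof}

We use three cases. In each of them the coefficients $n_a$ are obtained by
expanding the highest weight $-\xi$ in simple roots.

\begin{enumerate}
\item[(A)] $\g=\mathfrak{sl}_{k+l}$ with nodes $1-k,\dots,l-1$ along the diagram.
Then $\nil=A\otimes B$ with $A=(\C^k)^*$ and $B=\C^l$. For $\lambda,\mu\vdash n$
with at most $k$ and $l$ rows, $S_\lambda A\otimes S_\mu B=V_\levi(-\xi)$ for
$\xi=\xi(\lambda,\mu)$ given by
\[
 n_{-a}=\sum_{i>a}\lambda_i,\qquad n_a=\sum_{i>a}\mu_i\qquad(a\ge0).
\]
\item[(D)] $\g=\mathfrak{so}_{2k}$, $k\ge4$, with nodes $0,\dots,k-1$. The spin
nodes $0$ and $1$ are joined to the end $2$ of the chain $2,\dots,k-1$. Then
$\levi=\mathfrak{gl}_k$ and $\nil=\Lambda^2A$. For $\lambda\vdash2n$ with at most
$k$ rows, $S_\lambda A=V_\levi(-\xi)$ for $\xi=\xi(\lambda)$ given by
\[
 n_0=n,\qquad n_1=n-\lambda_1,\qquad n_a=\sum_{i>a}\lambda_i\quad(a\ge2).
\]
\item[(B)] $\g=\mathfrak{so}_{2k+1}$, $k\ge3$, with nodes $0,\dots,k-1$ and
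$\alpha_0$ short. Then $\Delta=\{\varepsilon_i\}\cup
\{\varepsilon_i+\varepsilon_j\mid i<j\}$. Put $y_i=e^{-\varepsilon_i}$. For
$\lambda$ with at most $k$ rows, $\ch V_\levi(-\xi)=s_\lambda(y)$ when
$n_a=\sum_{i>a}\lambda_i$ for all $a$.
\end{enumerate}

\section{Rigged configurations}\label{section.rc}

Let $\g$ be simply-laced with Cartan matrix $C$, and assume that $\varpi$ is
minuscule. This covers (A) and (D). Every root in $\Delta$ then has depth one.
Fix $N\ge2$ and $s\in\Z_{>0}\cup\{\infty\}$.

A \textbf{configuration} of size $\xi=\sum_an_a\alpha_a$ is a family
$\nu=(\nu^{(a)})_{a\in I}$ of partitions with $|\nu^{(a)}|=n_a$. Put
$m_i^{(a)}=m_i(\nu^{(a)})$. The \textbf{vacancy numbers} and the
\textbf{cocharge} are
\begin{equation}\label{equation.vacancy}
 p_i^{(a)}=N\min(i,s)\,\delta_{a0}-\sum_bC_{ab}\,Q_i(\nu^{(b)}),\qquad
 \cc(\nu)=\frac12\sum_{a,b,i}C_{ab}\,m_i^{(a)}Q_i(\nu^{(b)}).
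\end{equation}
We call $\nu$ \textbf{admissible} if $p_i^{(a)}\ge0$ for all $a$ and $i\ge1$, and
write $\Conf^{N,s}(\xi)$ for the set of such $\nu$. A \textbf{rigging} assigns to
each pair $(a,i)$ a partition inside the $m_i^{(a)}\times p_i^{(a)}$ rectangle.
Counting rigged configurations by $\cc(\nu)$ plus the total size of the rigging
gives
\[
 M_\xi(q)=\sum_{\nu\in\Conf^{N,s}(\xi)}q^{\cc(\nu)}
 \prod_{a,i}\qbin{p_i^{(a)}+m_i^{(a)}}{m_i^{(a)}}_q .
\]

Case (B) is handled by folding. In case (A) with $k=l$, let $\bar\nu$ be the
mirror image of $\nu$, so that $\bar\nu^{(a)}=\nu^{(-a)}$. For
$\xi=\sum_{a\ge0}n_a\alpha_a$ in case (B) define
\[
 M_\xi(q)=\sum_{\nu=\bar\nu}q^{\cc(\nu)}
 \prod_i\qbin{p_i^{(0)}+m_i^{(0)}}{m_i^{(0)}}_q\
 \prod_{a>0,\,i}\qbin{p_i^{(a)}+m_i^{(a)}}{m_i^{(a)}}_{q^2}.
\]
The sum is over the symmetric admissible configurations of type $A_{2k-1}$ with
$|\nu^{(\pm a)}|=n_a$, and $\cc$ and $p_i^{(a)}$ are computed in type $A_{2k-1}$.
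Up to $q\mapsto q^{-1}$, these polynomials are the fermionic forms
of~\cite{HKOTY,HKOTT} for $N$ equal KR modules of width $s$. Case (B) is type
$D_{k+1}^{(2)}$ with its spin node.

We recall the modules whose multiplicities they compute. Let $s$ be finite.
\begin{itemize}
\item In the simply-laced case put $\mathfrak c=\g\otimes\C[t]$ and
$E=V(s\varpi)$, and choose distinct numbers $z_1,\dots,z_N$.
\item In case (B) let $\sigma$ be the diagram automorphism of
$\mathfrak{so}_{2k+2}$ with fixed subalgebra $\g$. Let
$\mathfrak c\subset\mathfrak{so}_{2k+2}\otimes\C[t]$ be the subalgebra fixed by
$\sigma\otimes(t\mapsto-t)$. Let $E$ be the $\mathfrak{so}_{2k+2}$-module of
highest weight $(\frac s2,\dots,\frac s2)$, which restricts to $V(s\varpi)$ on
$\g$. Choose nonzero numbers $z_1,\dots,z_N$ with distinct squares.
\end{itemize}
Let $x\otimes t^j$ act on $E^{\otimes N}$ by $\sum_hz_h^j\,x^{(h)}$, where
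$x^{(h)}$ acts on the $h$-th factor. This $\mathfrak c$-module is generated by
the tensor product $v$ of the highest weight vectors. The degree in $t$ defines
a filtration $U(\mathfrak c)_{\le j}\,v$. The associated graded module $F$ is the
\textbf{fusion product} of~\cite{FL,KV}. It is generated by the image $\bar v$
of $v$.

The next theorem is a special case of results on fusion products of KR modules.
It is due to Ardonne--Kedem and Di~Francesco--Kedem in the untwisted
case~\cite{AK,DK} (see also~\cite[Section~1]{Naoi}), and to Lin in the twisted
case~\cite{Lin}. We use the twisted case only for $g^\pm$.

\begin{theorem}\label{theorem.fusion}
The graded character of $F$ is $\sum_\xi M_\xi(q)\ch V(Ns\varpi-\xi)$, summed
over the $\xi\in\sum_a\Z_{\ge0}\alpha_a$ for which $Ns\varpi-\xi$ is dominant.
\end{theorem}

We shall let $s$ tend to infinity. Write $\Conf^N(\xi)=\Conf^{N,\infty}(\xi)$.

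\begin{lemma}\label{lemma.center}
If $s\ge\sum_an_a$, then $\Conf^{N,s}(\xi)=\Conf^N(\xi)$, and the vacancy numbers
with $m_i^{(a)}>0$ agree. For every $\nu\in\Conf^N(\xi)$,
\begin{equation}\label{equation.center}
 \cc(\nu)+\frac12\sum_{a,i}m_i^{(a)}p_i^{(a)}=\frac{Nn_0}2 .
\end{equation}
\end{lemma}

\begin{proof}
No row is longer than $s$. For $i\le s$ the two kinds of vacancy numbers are
equal, and for $i\ge s$ both are weakly increasing in $i$. This proves the first
claim. For the second, multiply the first formula in~\eqref{equation.vacancy} by
$m_i^{(a)}$, sum over $a$ and $i$, and use $\sum_ii\,m_i^{(0)}=n_0$.
\end{proof}

Following~\cite{OSS}, we now cut a configuration into columns. The $i$-th
\textbf{column} of $\nu$ is the vector in $\Z_{\ge0}^I$ whose $a$-th entry is the
height of the $i$-th column of $\nu^{(a)}$. The distinct nonzero columns form a
chain $c_1>\dots>c_K$ in the componentwise order. Let $u_h\ge1$ be the number of
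occurrences of $c_h$, and put $i_h=u_1+\dots+u_h$ and $c_{K+1}=0$. Conversely,
any such chain with any multiplicities defines a configuration, by placing the
columns side by side.

\begin{proposition}\label{proposition.columns}
For $s=\infty$ we have
\begin{equation}\label{equation.linear}
 n_a=\sum_hu_hc_{h,a},\qquad m_{i_h}^{(a)}=c_{h,a}-c_{h+1,a},\qquad
 p_{i_h}^{(a)}=\sum_{f\le h}u_f\bigl(N\delta_{a0}-(Cc_f)_a\bigr),
\end{equation}
and all other $m_i^{(a)}$ vanish. The configuration is admissible if and only if
all $p_{i_h}^{(a)}$ are nonnegative. In that case $c_{1,a}\le N(C^{-1})_{a0}$ for
all $a$.
\end{proposition}

\begin{proof}
The formulas hold because $Q_i(\nu^{(a)})$ is the number of boxes in the first
$i$ columns. As a function of $i$, the vacancy number vanishes at $0$, is affine
on each of the intervals cut out by $0,i_1,\dots,i_K$, and is weakly increasing
after $i_K$. This gives the criterion. Finally $p_1^{(a)}\ge0$ says that
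$(Cc_1)_a\le N\delta_{a0}$, and the entries of $C^{-1}$ are nonnegative.
\end{proof}

\begin{example}\label{example.321}
Take case (A) with $N=3$ and $\lambda=\mu=(3,2,1)$. The sizes of the
$\nu^{(a)}$ are $1,3,6,3,1$. The inequalities $p_1^{(a)}\ge0$ force
$c_1=(1,2,3,2,1)$, and $p_2^{(1)}\ge0$ excludes $\nu^{(0)}=(4,1,1)$. Two
configurations remain. We show the vacancy number of each row as a subscript:
\[
\begin{array}{c|ccccc}
 a&-2&-1&0&1&2\\ \hline
 \nu&(1_0)&(2_0,1_0)&(3_3,2_2,1_1)&(2_0,1_0)&(1_0)\\
 \nu'&(1_0)&(2_1,1_0)&(2_0,2_0,2_0)&(2_1,1_0)&(1_0)
\end{array}
\]
\end{example}

\section{The $\sltwo$-structure on rigged configurations}\label{section.sl2}

\subsection{The limit of large width}

For $\beta\in\Delta$ put $\kappa_\beta=2$ if we are in case (B) and $\beta$ is
long. Put $\kappa_\beta=1$ otherwise.

\begin{proposition}\label{proposition.limit}
Let $s\ge2n$. Modulo terms $e^{-\xi}$ with $\xi$ of depth greater than $n$,
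\[
 \sum_\xi M_\xi(q)\ch V_\levi(-\xi)\equiv
 \prod_{\beta\in\Delta}\prod_{j=1}^{N-1}\frac1{1-q^{j\kappa_\beta}e^{-\beta}},
\]
where the sum is over the $\xi\in\sum_a\Z_{\ge0}\alpha_a$ such that $-\xi$ is
dominant for $\levi$.
\end{proposition}

\begin{proof}
We compute the character of $F$ near its highest weight in two ways.

\smallskip\noindent\textbf{Step 1.} We find a spanning set. Choose a basis of
$\mathfrak c$ consisting of homogeneous weight vectors. If the weight of a basis
element has nonnegative depth, it maps $v$ into $\C v$, because $\C v$ is the
whole part of $E^{\otimes N}$ of depth zero below $Ns\varpi$.

The other basis elements can be taken to be $f_{\beta,j}$, for $\beta\in\Delta$
and $j\ge0$, of weight $-\beta$ and degree $j\kappa_\beta$, with
\begin{equation}\label{equation.action}
 f_{\beta,j}\,v=\sum_{h=1}^Nz_h^{j\kappa_\beta}\,v_{\beta,h}
\end{equation}
for vectors $v_{\beta,h}$ which do not depend on $j$. This is clear except for
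$\beta=\varepsilon_i$ in case (B). There we take
$f_{\beta,j}=(f+(-1)^j\sigma f)\otimes t^j$, where $f$ is a root vector for
$-\varepsilon_i-\varepsilon_{k+1}$. The root $-\varepsilon_i+\varepsilon_{k+1}$ of
$\sigma f$ is orthogonal to the highest weight of $E$. So $\sigma f$ kills the
highest weight vector, and~\eqref{equation.action} holds again.

Divide $T^j$ by $\prod_h(T-z_h^{\kappa_\beta})$. By~\eqref{equation.action}, for
$j\ge N$ the vector $f_{\beta,j}v$ is a linear combination of the
$f_{\beta,j'}v$ with $j'<N$. These have lower degree, so $f_{\beta,j}\bar v=0$.
Thus every basis element other than the $f_{\beta,j}$ with $j<N$ maps $\bar v$
into $\C\bar v$. By the Poincar\'e--Birkhoff--Witt theorem, $F$ is spanned by the
ordered monomials in the $f_{\beta,j}$ with $j<N$, applied to $\bar v$.

\smallskip\noindent\textbf{Step 2.} The number of these monomials of weight
$-\xi$ is the coefficient of $e^{-\xi}$ in $(\ch S(\nil))^N$. The module
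$V_\levi(s\varpi)$ is one-dimensional. If $\xi$ has depth at most $s$,
Lemma~\ref{lemma.verma} therefore identifies this number with the multiplicity of
the weight $Ns\varpi-\xi$ in $E^{\otimes N}$, and hence in $F$. So the monomials
of these weights form a basis, and
\[
 e^{-Ns\varpi}\ch_qF\equiv
 \prod_{\beta\in\Delta}\prod_{j=0}^{N-1}\frac1{1-q^{j\kappa_\beta}e^{-\beta}} .
\]

\smallskip\noindent\textbf{Step 3.} If $\xi$ has depth at most $n$, then
$\langle Ns\varpi-\xi,\alpha_0^\vee\rangle\ge Ns-2n\ge n$. In particular
$Ns\varpi-\xi$ is dominant exactly when $-\xi$ is dominant for $\levi$.
Theorem~\ref{theorem.fusion} and Lemma~\ref{lemma.verma} give
\[
 e^{-Ns\varpi}\ch_qF\equiv\ch S(\nil)\sum_\xi M_\xi(q)\ch V_\levi(-\xi).
\]
The factors with $j=0$ in Step 2 multiply to $\ch S(\nil)$. This series is
invertible, since its part of depth zero is $1$. Cancelling it completes the
proof.
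\end{proof}

\subsection{Multiplicity spaces}

For $\nu\in\Conf^N(\xi)$ define the $\sltwo$-module
\[
 X_\nu=\bigotimes_{a,i}S^{m_i^{(a)}}V_{p_i^{(a)}} .
\]
In type $A$ the next theorem is equivalent to Kirillov's
formula~\cite{K92,K15}.

\begin{theorem}\label{theorem.sl2}
Let $\g$ be simply-laced, $\varpi$ minuscule, $d\ge0$, and let $-\xi$ be a weight
in the root lattice which is dominant for $\levi$. As $\sltwo$-modules,
\[
 \Hom_\levi\bigl(V_\levi(-\xi),\,S(\nil\otimes V_d)\bigr)\cong
 \bigoplus_{\nu\in\Conf^{d+2}(\xi)}X_\nu .
\]
\end{theorem}

\begin{proof}
If some $n_a$ is negative, both sides vanish. Otherwise put $N=d+2$ and take
$s\ge2\sum_an_a$. The product in Proposition~\ref{proposition.limit} is the
character of $S(\nil\otimes W)$, where $W$ has the character
$q+\dots+q^{N-1}=q^{N/2}\chi_{V_d}(q)$. The module $V_\levi(-\xi)$ can occur only
in the $n_0$-th symmetric power. So the left side of the theorem has the
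character $q^{-Nn_0/2}M_\xi(q)$. By~\eqref{equation.gauss} and
Lemma~\ref{lemma.center}, the term of $\nu$ in $M_\xi(q)$ is
$q^{Nn_0/2}\chi_{X_\nu}(q)$.
\end{proof}

For $d=1$ in case (A), this and~\eqref{equation.kronecker}
give~\eqref{equation.intro}, with $\nu$ running over
$\Conf^3(\xi(\lambda,\mu))$.

Now let $\lambda=\mu$ and $k=l\ge\max(3,\ell(\lambda))$. Let $Z_\nu$ be the
product of the factors of $X_\nu$ with $a=0$, and $H_\nu$ the product of those
with $a>0$. Then $X_\nu=H_{\bar\nu}\otimes Z_\nu\otimes H_\nu$. Order
configurations lexicographically.

\begin{theorem}\label{theorem.sl2square}
With $\nu$ running over $\Conf^3(\xi(\lambda,\lambda))$,
\[
 \bigoplus_{\ell(\gamma)\le2}V_{\gamma_1-\gamma_2}^{\oplus g^+(\lambda,\gamma)}
 \cong\bigoplus_{\bar\nu<\nu}X_\nu\ \oplus\
 \bigoplus_{\bar\nu=\nu}Z_\nu\otimes S^2H_\nu .
\]
The same holds for $g^-$ with $\Lambda^2H_\nu$ in place of $S^2H_\nu$.
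\end{theorem}

\begin{proof}
Let $n=|\lambda|$. Take case (B) with $N=3$ and $s$ large. The product in
Proposition~\ref{proposition.limit} is that of Lemma~\ref{lemma.trace} with
$w=(q,q^2)$. Compare the coefficients of $s_\lambda(y)$. We have
$s_\gamma(q,q^2)=q^{3n/2}\chi_{V_{\gamma_1-\gamma_2}}(q)$ for two-row $\gamma$.
By~\eqref{equation.gauss}, and by~\eqref{equation.center} in type $A_{2k-1}$, the
term of $\nu=\bar\nu$ in $M_\xi(q)$ is
$q^{3n/2}\chi_{Z_\nu}(q)\chi_{H_\nu}(q^2)$. Hence
\[
 \sum_{\ell(\gamma)\le2}(g^+-g^-)\chi_{V_{\gamma_1-\gamma_2}}(q)
 =\sum_{\bar\nu=\nu}\chi_{Z_\nu}(q)\chi_{H_\nu}(q^2).
\]
On the other hand $X_{\bar\nu}\cong X_\nu$, so~\eqref{equation.intro} gives
\[
 \sum_{\ell(\gamma)\le2}(g^++g^-)\chi_{V_{\gamma_1-\gamma_2}}(q)
 =2\sum_{\bar\nu<\nu}\chi_{X_\nu}(q)
 +\sum_{\bar\nu=\nu}\chi_{Z_\nu}(q)\chi_{H_\nu}(q)^2 .
\]
Take half the sum and half the difference. The characters of $S^2H$ and
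$\Lambda^2H$ are $\frac12(\chi_H(q)^2\pm\chi_H(q^2))$, so the claim follows.
\end{proof}

\begin{example}
In Example~\ref{example.321} we have
\[
 X_\nu=V_3\otimes V_2\otimes V_1=V_6\oplus V_4^{\oplus2}\oplus V_2^{\oplus2}\oplus V_0,
 \qquad X_{\nu'}=V_1\otimes V_1=V_2\oplus V_0 .
\]
So $[3,2,1]\otimes[3,2,1]$ contains $[6]$, $[5,1]$, $[4,2]$, $[3,3]$ with the
multiplicities $1,2,3,2$. Both configurations are symmetric, with $H_\nu=V_0$ and
$H_{\nu'}=V_1$. Hence one copy of $[3,3]$ lies in the exterior square, and all the
other constituents just listed lie in the symmetric square.
\end{example}

\section{Combinatorial rule}\label{section.rule}

\subsection{Trees}

It remains to decompose $S^mV_p$ without subtraction. Apply
Theorem~\ref{theorem.sl2} to $\g=\sltwo$ with $d=p$ and $\xi=m\alpha_0$. A
configuration is a partition $\rho$ of $m$. Since $Q_i(\rho)\le i\ell(\rho)$,
with equality for $i=1$, it is admissible exactly when $2\ell(\rho)\le p+2$. We
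obtain the KOH identity
\begin{equation}\label{equation.KOH}
 S^mV_p\cong\bigoplus_{\substack{\rho\vdash m\\2\ell(\rho)\le p+2}}\
 \bigotimes_iS^{m_i(\rho)}V_{(p+2)i-2Q_i(\rho)} .
\end{equation}
The trees below record repeated use of~\eqref{equation.KOH}, as in~\cite{PPS}. We
replace each run of steps with $\rho=(1^m)$ by a single integer label. This makes
the set of trees independent of $p$.

\begin{definition}\label{definition.tree}
A \textbf{tree of size} $1$ is a single leaf. A \textbf{tree of size} $m\ge2$ has
a root decorated by a partition $\rho\ne(1^m)$ of $m$. For each distinct part $i$
of $\rho$, in increasing order, the root has a child, and this child is the root
of a tree of size $m_i(\rho)$.

A \textbf{labeling of weight} $p\ge0$ assigns an integer $j(v)\ge0$ to each
internal vertex $v$, subject to the following condition. Give the root the weight
$p$. If an internal vertex $v$ has size $m$, partition $\rho$ and weight $w(v)$,
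put
\[
 b(v)=w(v)+2-2(m-1)\,j(v),
\]
and give the child belonging to $i$ the weight $i\,b(v)-2Q_i(\rho)$. We require
that $b(v)\ge2\ell(\rho)$ at every internal vertex.
\end{definition}

The condition implies that all weights are nonnegative.

\begin{proposition}\label{proposition.tree}
For $m\ge1$ and $p\ge0$,
\[
 S^mV_p\cong\bigoplus\ \bigotimes_{v\text{ a leaf}}V_{w(v)},
\]
summed over the trees of size $m$ with a labeling of weight $p$. Such a tree has
at most $m$ leaves and at most $m-1$ internal vertices. All its weights and
labels are at most $m(p+2)$.
\end{proposition}

\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. Let $m\ge2$. The term
$\rho=(1^m)$ in~\eqref{equation.KOH} is $S^mV_{p-2(m-1)}$, and it is present
exactly when $p-2(m-1)\ge0$. Expand this term by~\eqref{equation.KOH} again, and
continue as long as it is present. With $b=p+2-2(m-1)j$ the result is
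\[
 S^mV_p\cong\bigoplus_{j\ge0}\
 \bigoplus_{\substack{\rho\vdash m,\ \rho\ne(1^m)\\2\ell(\rho)\le b}}\
 \bigotimes_iS^{m_i(\rho)}V_{ib-2Q_i(\rho)} .
\]
Here $\sum_im_i(\rho)=\ell(\rho)\le m-1$. So the induction hypothesis applies to
each factor, and it also gives the bounds on the numbers of vertices.

The child belonging to $i$ has size $m'\le m/i$ and weight $w'$ with
$w'+2\le ib\le i(p+2)$. Hence $m'(w'+2)\le m(p+2)$. Together with $j\le p+2$ this
proves the last claim.
\end{proof}

\begin{example}
For $m=p=3$ the label of the root must be $0$. The partition $(3)$ gives one leaf
of weight $9$, and $(2,1)$ gives two leaves of weights $1$ and $4$. Thus
$S^3V_3\cong V_9\oplus(V_1\otimes V_4)\cong V_9\oplus V_5\oplus V_3$.
\end{example}

\subsection{The rule}

From now on $N=3$ and $s=\infty$. In case (A) the vacancy numbers are thus
\[
 p_i^{(a)}=3i\,\delta_{a0}+Q_i(\nu^{(a-1)})-2Q_i(\nu^{(a)})+Q_i(\nu^{(a+1)}),
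\]
where partitions outside the diagram are empty.

\begin{definition}\label{definition.marked}
A \textbf{marked configuration} of size $\xi$ consists of
\begin{enumerate}
\item a configuration $\nu\in\Conf^3(\xi)$;
\item for each $(a,i)$ with $m_i^{(a)}>0$, a tree of size $m_i^{(a)}$ with a
labeling of weight $p_i^{(a)}$;
\item a marking of the sequence of the weights of all leaves, read in
lexicographic order of $(a,i)$ and from left to right within each tree.
\end{enumerate}
Its \textbf{value} is the value of the marking.
\end{definition}

\begin{theorem}\label{theorem.main}
Let $\gamma\vdash n$ have at most two rows.
\begin{enumerate}
\item For all $\lambda,\mu\vdash n$, the Kronecker coefficient
$g(\lambda,\mu,\gamma)$ is the number of marked configurations in case {\rm(A)}
of size $\xi(\lambda,\mu)$ and value $\gamma_1-\gamma_2$.
\item For all $\lambda\vdash2n$, the plethysm coefficient
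$\langle s_\gamma[e_2],s_\lambda\rangle=\langle s_\gamma[h_2],s_{\lambda'}\rangle$
is the number of marked configurations in case {\rm(D)} of size $\xi(\lambda)$
and value $\gamma_1-\gamma_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By~\eqref{equation.kronecker} and~\eqref{equation.plethysm}, the coefficient is
the multiplicity of $V_{\gamma_1-\gamma_2}$ in
$\Hom_\levi(V_\levi(-\xi),S(\nil\otimes V_1))$. Theorem~\ref{theorem.sl2}
decomposes this module according to part (1) of
Definition~\ref{definition.marked}. Proposition~\ref{proposition.tree} decomposes
each $X_\nu$ according to part (2), and~\eqref{equation.CG} decomposes the result
according to part (3). The two plethysm coefficients are equal because the
involution $\omega$ sends $s_\gamma[e_2]$ to $s_\gamma[h_2]$, the inner degree
being even.
\end{proof}

Since $g(\lambda,\mu,\gamma')=g(\lambda,\mu',\gamma)$, the theorem also covers a
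shape with two columns.

\begin{example}
Take case (D) with $k=4$ and $\lambda=(2,2,1,1)$. Then
$(n_0,n_1,n_2,n_3)=(3,1,2,1)$. The only admissible configuration is
\[
 \nu^{(0)}=(2_2,1_1),\qquad \nu^{(1)}=(1_0),\qquad
 \nu^{(2)}=(1_0,1_0),\qquad \nu^{(3)}=(1_0).
\]
It has one marking of value $3$ and one of value $1$. So $s_{2211}$ occurs once
in each of $s_3[e_2]$ and $s_{21}[e_2]$.
\end{example}

The \textbf{reduced Kronecker coefficient} $\bar g(\lambda,\mu,\gamma)$ is the
stable value of the Kronecker coefficient when long first rows are added to all
three partitions. With $c^\lambda_{\pi\theta\eta}=
\langle s_\lambda,s_\pi s_\theta s_\eta\rangle$, Littlewood's
formula~\cite{Lit,BDO} states that
\[
 \bar g(\lambda,\mu,\gamma)=\sum_{\pi,\rho,\tau,\theta,\eta,\zeta}
 g(\pi,\rho,\tau)\,c^\lambda_{\pi\theta\eta}\,c^\mu_{\rho\theta\zeta}\,
 c^\gamma_{\tau\eta\zeta} .
\]
Only $\tau\subset\gamma$ contributes. This yields a rule for the three-row
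coefficients in the stable range.

\begin{corollary}\label{corollary.reduced}
If $\ell(\gamma)\le2$, then Theorem~\ref{theorem.main} and the
Littlewood--Richardson rule interpret every factor in this sum, for arbitrary
$\lambda$ and $\mu$. Hence they give a positive rule for
$\bar g(\lambda,\mu,\gamma)$.
\end{corollary}

\subsection{Kronecker squares}

Keep the notation of Theorem~\ref{theorem.sl2square}. A \textbf{wing} of $\nu$
consists of labeled trees as in Definition~\ref{definition.marked} for the pairs
$(a,i)$ with $a>0$, together with a marking of their leaves. Order the wings of
$\nu$ lexicographically. A \textbf{winged configuration} consists of
\begin{enumerate}
\item $\nu\in\Conf^3(\xi(\lambda,\lambda))$, a wing $\omega^+$ of $\nu$, and a
wing $\omega^-$ of $\bar\nu$;
\item an integer $y$ with $0\le y\le\min(\val\omega^-,\val\omega^+)$;
\item labeled trees for the pairs $(0,i)$, and a marking of the sequence formed by
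$\val\omega^-+\val\omega^+-2y$ and the weights of their leaves.
\end{enumerate}
Its value is that of the marking in (3).

\begin{theorem}\label{theorem.square}
Let $\lambda,\gamma\vdash n$ with $\ell(\gamma)\le2$. Then $g^+(\lambda,\gamma)$
is the number of winged configurations of value $\gamma_1-\gamma_2$ such that
either $(\bar\nu,\omega^-)<(\nu,\omega^+)$ lexicographically, or
$(\bar\nu,\omega^-)=(\nu,\omega^+)$ and $y$ is even. The same holds for
$g^-(\lambda,\gamma)$ with $y$ odd.
\end{theorem}

\begin{proof}
By Proposition~\ref{proposition.tree} and~\eqref{equation.CG} we have
$H_\nu\cong\bigoplus_\omega V_{\val\omega}$, summed over the wings of $\nu$. For
$\bar\nu<\nu$ the data (1) and (2) therefore decompose
$H_{\bar\nu}\otimes H_\nu$. For $\bar\nu=\nu$ we use
\[
 S^2H_\nu\cong\bigoplus_{\omega^-<\omega^+}V_{\val\omega^-}\otimes V_{\val\omega^+}
 \ \oplus\ \bigoplus_\omega S^2V_{\val\omega}
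\]
and its analogue for $\Lambda^2$. The summand $V_{2e-2y}$ of $V_e\otimes V_e$
lies in $S^2V_e$ for even $y$ and in $\Lambda^2V_e$ for odd $y$. The data (3)
decompose the tensor product with $Z_\nu$. Now apply
Theorem~\ref{theorem.sl2square}.
\end{proof}

\subsection{Polytopes and complexity}

The \textbf{skeleton} of a marked configuration is its chain of distinct columns
$c_1>\dots>c_K$ together with its unlabeled trees. By~\eqref{equation.linear} the
sizes of the trees are determined by the chain. The remaining data are the
integers $u_h$, $j(v)$ and $x_h$.

\begin{theorem}\label{theorem.polytope}
\leavevmode
\begin{enumerate}
\item Fix $k$ and $l$. There are finitely many rational polyhedra $P_\Sigma$ and
affine maps $\pi_\Sigma$, with bounded fibers on $P_\Sigma$, such that
\[
 g(\lambda,\mu,\gamma)=\sum_\Sigma\#\bigl\{\text{integer points }z\in P_\Sigma
 \bigm|\pi_\Sigma(z)=(\xi(\lambda,\mu),\gamma_1-\gamma_2)\bigr\}
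\]
whenever $\ell(\lambda)\le k$, $\ell(\mu)\le l$, $\ell(\gamma)\le2$ and the three
partitions have the same size. The analogous statement holds for
$\langle s_\gamma[e_2],s_\lambda\rangle$.
\item For $\ell(\gamma)\le2$ the functions $g(\lambda,\mu,\gamma)$,
$g^\pm(\lambda,\gamma)$, $\bar g(\lambda,\mu,\gamma)$ and
$\langle s_\gamma[e_2],s_\lambda\rangle$ are in $\#\mathsf P$, where partitions are
given as lists of parts in binary and the numbers of rows of $\lambda$ and $\mu$
are unbounded. In particular, deciding their positivity is in $\mathsf{NP}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Proposition~\ref{proposition.columns} the first column of an admissible
configuration is bounded independently of $\xi$. So there are finitely many
chains, and finitely many skeletons $\Sigma$.

Fix $\Sigma$. By~\eqref{equation.linear}, $\xi$ and the numbers $p_{i_h}^{(a)}$
are linear functions of $u$. By Definition~\ref{definition.tree}, all $w(v)$ and
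$b(v)$ are then affine functions of $(u,j)$ with integer coefficients. Hence the
conditions
\[
 u_h\ge1,\qquad p_{i_h}^{(a)}\ge0,\qquad j(v)\ge0,\qquad b(v)\ge2\ell(\rho),
\]
together with~\eqref{equation.marking}, define a rational polyhedron $P_\Sigma$ in
the variables $(u,j,x)$. Its integer points are the marked configurations with
skeleton $\Sigma$. Let $\pi_\Sigma$ be the map giving the size and the value.
Fixing $\xi$ bounds $u$, then $j$, and then $x$. The claim now follows from
Theorem~\ref{theorem.main}.

(2) Take $k$ and $l$ as small as allowed, and let $R$ be the rank of $\g$. In
cases (A) and (D) we have $(C^{-1})_{a0}\le R$. By
Proposition~\ref{proposition.columns}, each $\nu^{(a)}$ has at most $3R$ rows. So
$K\le3R^2$, and by Proposition~\ref{proposition.tree} the trees have at most
$6R^2$ vertices in total. Each internal vertex carries a partition of size at
most $3R$.

Put $H=\sum_an_a$. Then $u_h\le H$, and the vacancy number of any row is at most
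$4H$. By Proposition~\ref{proposition.tree}, all weights, labels and marks are at
most $3R(4H+2)$. Thus a marked configuration has a canonical encoding
$(\Sigma,u,j,x)$ whose length is polynomial in $R$ and $\log H$. The conditions
in the proof of (1) can be checked in polynomial time. This proves the claim for
$g$ and for the plethysm coefficients.

The same bounds hold for winged configurations, and lexicographic comparison
takes polynomial time. This proves the claim for $g^\pm$. For $\bar g$ use
Corollary~\ref{corollary.reduced}. Every partition in the sum is contained in
$\lambda$, $\mu$ or $\gamma$, and Littlewood--Richardson coefficients count
integer hives~\cite{KT}, which have encodings of polynomial length.
\end{proof}

\subsection{Open questions}

Our argument depends on the fact that an $\sltwo$-module is determined by a
character in one variable. It does not give a rule for general $\gamma$ with
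three or more rows, and the full Kronecker problem remains open.

\begin{question}
Is there a common generalization of Theorem~\ref{theorem.main} and Blasiak's
rule~\cite{Bl} to the shapes with $\gamma_3\le1$? This would require replacing
$\sltwo$ by $\mathfrak{gl}(2|1)$.
\end{question}

\begin{question}
The proofs compare characters. Can the corresponding $\sltwo$-crystal operators
be described directly on Littlewood--Richardson tableaux, through the bijection
of~\cite{KSS}?
\end{question}

\begin{question}
Can the positivity of $g(\lambda,\mu,\gamma)$ for $\ell(\gamma)\le2$ be decided in
polynomial time?
\end{question}

\end{document}
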